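\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\shape}[1]{\mathcal{S}(#1)}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[The asymptotic shape vanishes at criticality]{The asymptotic shape of the contact process vanishes at criticality}
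\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35, 82B43.}

\begin{abstract}
We show that the asymptotic shape of the contact process in $\Zd$ shrinks to a point when the infection parameter decreases to its critical value. The speed of the infection is therefore continuous across the phase transition, and the critical process is sub-ballistic. This was known for $d=1$; we prove it for every $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

In the contact process on $\Zd$, infected sites recover at rate $1$ and transmit the infection to each of their $2d$ neighbors at rate $\lambda$. An infection started at the origin has a positive probability to last forever exactly when $\lambda$ exceeds a critical value $\lambda_c$. Extinction at $\lambda_c$ itself is a theorem of Bezuidenhout and Grimmett~\cite{BG}.

Above $\lambda_c$, the growth is described by a shape theorem \cite{DG82,BG,Dur91,GM12}. Let $H_t$ be the set of sites that have been infected by time $t$. There is a norm $\mu_\lambda$ on $\Rd$, with unit ball $\shape{\lambda}$, such that for every $\theta>0$, almost surely on the event of survival,
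\begin{equation}\label{E:shape}
(1-\theta)t\,\shape{\lambda}\subset H_t+[0,1]^d\subset(1+\theta)t\,\shape{\lambda}\qquad\text{for all large }t.
\end{equation}
Garet, Marchand and Th\'eret~\cite{GMT} proved that $\lambda\mapsto\shape{\lambda}$ is continuous on $(\lambda_c,+\infty)$. Their proof relies on estimates that are uniform only away from $\lambda_c$. It does not decide whether a barely supercritical infection is slow, or whether the speed jumps at the transition.

The purpose of this paper is to exclude such a jump. Write $|\cdot|$ for the Euclidean norm and $\Ball(R)$ for the closed ball of radius $R$ centered at $0$.

\begin{theorem}\label{T:main}
In every dimension $d\ge1$,
$$\lim_{\lambda\downarrow\lambda_c}\ \max_{x\in\shape{\lambda}}|x|=0,\qquad\text{that is,}\qquad\lim_{\lambda\downarrow\lambda_c}\ \min_{|x|=1}\mu_\lambda(x)=+\infty .$$
\end{theorem}

The second part of the following corollary says that the critical process is sub-ballistic.

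\begin{coro}\label{C:main}
\begin{enumerate}
\item Set $\shape{\lambda}=\{0\}$ for $\lambda\le\lambda_c$. Then $\lambda\mapsto\shape{\lambda}$ is continuous on $(0,+\infty)$ for the Hausdorff distance.
\item For every $\theta>0$, there exist $A,B>0$ such that
$$\forall t\ge0\qquad\P_{\lambda_c}\big(H_t\not\subset\Ball(\theta t)\ \big|\ \text{the infection is alive at time }t\big)\le Ae^{-Bt}.$$
\end{enumerate}
\end{coro}

For $d=1$, Theorem~\ref{T:main} states that the edge speed vanishes continuously at $\lambda_c$. This goes back to Durrett and Griffeath~\cite{DG83}; see also \cite[Chapter VI, Section 3]{Lig} and~\cite{Dur84}. Hartarsky and Szab\'o~\cite{HS} proved the analogous statement for oriented percolation with an arbitrary finite neighborhood, again in one space dimension. Still for $d=1$, Duminil-Copin, Tassion and Teixeira~\cite{DTT} showed that the width of the critical cluster grows with an exponent smaller than $1$. For sufficiently spread-out models with $d>4$, the lace expansion gives a diffusive critical two-point function~\cite{HSak}. To our knowledge, Theorem~\ref{T:main} is new for every $d\ge2$. Our proof is by contradiction and gives no rate.

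Suppose that the speed tends to some $v>0$. Then the critical process has paths of duration $m$ and speed close to $v$ with a probability which is polynomial in $m$. These paths are almost straight, because $v$ is maximal. We want to glue them together and make the critical process survive. When $d=1$, paths of opposite velocities cross, and gluing is free. When $d\ge2$ they need not meet, and the large infected boxes used in~\cite{BG} are not available without survival.

We therefore start new paths from single infected sites. We first show that such a trial succeeds with probability at least of order $1/m$. A path of duration $m$ offers $m$ starting points, but the trials are correlated, and a second moment computation loses a factor $\log m$. Straightness improves this loss to $\eps\log m$, with $\eps$ arbitrarily small. This is enough to run an induction on scales, in which the branches created at small scales supply additional starting points for the larger scales, until the logarithm disappears.

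Several ingredients have known ancestors. Duminil-Copin and Hammond~\cite{DCH} proved that the self-avoiding walk is sub-ballistic by bending ballistic walks, with a different method. Our use of pivotal points is in the spirit of the mean-field bound of Aizenman and Barsky~\cite{AB} and of the OSSS inequality~\cite{OSSS}. The recursion in Lemma~\ref{L:lineage} is inspired by the intrinsic one-arm estimate of Kozma and Nachmias~\cite{KN}. Proposition~\ref{P:launch} is a version, for adapted random sets, of the classical lower bound on hitting probabilities by capacities (see \cite{BPP}).

Section~2 fixes the notation, recalls the results we quote and selects the scales at which we work. In Section~3 we build one trial, and in Section~4 we launch many trials at once. Section~5 contains the induction on scales. Section~6 concludes with a block construction.

\section{Notation and known results}

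\subsection{Graphical construction}

We use the construction of Harris~\cite{Har}. Each site $x$ carries a Poisson process of crosses with rate $1$ and, for each neighbor $y$, a Poisson process of arrows from $x$ to $y$ with rate $\lambda$. All these processes are independent. We call their points the \emph{marks} of $x$, and $\cF_t$ is generated by the marks up to time $t$.

An \emph{open path} is a right-continuous trajectory $(\gamma_t)$ in $\Zd$ which jumps only along arrows and meets no cross. A \emph{path from $A$} is an open path starting in $A$ at time $0$. The set of positions of these paths at time $t$ is $\xi^A_t$, and we write $\xi_t=\xi^{\{0\}}_t$. Initial sets are always finite. With $\N=\{0,1,\dots\}$, we set
$$\cC^A=\{(x,t)\in\Zd\times\N:\ x\in\xi^A_t\}.$$
Let $\cN_t$ be the largest number of jumps made up to time $t$ by a path from the origin. Counting chains of arrows gives
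\begin{equation}\label{E:jumps}
\P_\lambda(\cN_t\ge k)\le(2d\lambda t)^k/k!\,.
\end{equation}

\subsection{Classical results}

The compact convex set $\shape{\lambda}$ is non-decreasing in $\lambda$, and is invariant under permutations and sign changes of the coordinates. Besides~\eqref{E:shape}, we need two results.

\begin{prop}\label{P:known}
\begin{enumerate}
\item \textup{(Bezuidenhout--Grimmett \cite{BG}.)} At $\lambda=\lambda_c$, the process started from a finite set dies out almost surely.
\item \textup{(Garet--Marchand \cite[Theorem 1.4]{GM14}.)} For $\lambda>\lambda_c$ and $\theta>0$, there exist $A,B>0$ such that $\P_\lambda(H_t\not\subset(1+\theta)t\,\shape{\lambda})\le Ae^{-Bt}$ for all $t\ge0$.
\end{enumerate}
\end{prop}

\subsection{Extreme directions}

The case $d=1$ of Theorem~\ref{T:main} being known, we suppose that $d\ge2$. We work under $\P=\P_{\lambda_c}$ and we assume, until a contradiction is reached in Section~6, that
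\begin{equation}\label{E:hyp}
v=\max\Big\{|x|:\ x\in\bigcap_{\lambda>\lambda_c}\shape{\lambda}\Big\}>0 .
\end{equation}
By monotonicity in $\lambda$ and Proposition~\ref{P:known},
\begin{equation}\label{E:LD}
\text{for each $\theta>0$, \quad $\P\big(H_t\not\subset\Ball((v+\theta)t)\big)$ decays exponentially in $t$.}
\end{equation}

Let $W$ be the orbit of a maximizer in \eqref{E:hyp} under the symmetries of the lattice. Then $W=-W$ and $W$ spans $\Rd$, so $W$ has at least four points, all on the same sphere. If $w,w',w''\in W$ are distinct, $w'-w$ and $w''-w$ are linearly independent. The vectors $g$ with $g\cdot(w'-w)>0>g\cdot(w''-w)$ thus form a non-empty open cone. We can therefore fix $a\in(0,1)$ and, for each $w\in W$, a basis $G_w$ of $\Rd$ made of unit vectors, such that
\begin{gather}
\forall y\in\Rd\qquad\max_{g\in G_w}|g\cdot y|\ge a|y|\quad\text{and}\quad\min_{w'\in W}w'\cdot y\le-a|y|,\label{E:geom1}\\
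\forall g\in G_w\quad\exists w^+,w^-\in W\qquad g\cdot(w^+-w)\ge a,\quad g\cdot(w^--w)\le-a.\label{E:geom2}
\end{gather}
A \emph{$w$-height} is a function $\phi(x,t)=g\cdot(x-tw)$ with $g\in G_w$. It is constant along trajectories of velocity $w$.

The letters $c$ and $C$ denote positive constants that depend only on $d$ and $W$, and may change from line to line. Numbered constants have the same dependence and keep their value. We fix an integer $\kappa\ge\max(1,v,4e^2d\lambda_c)$ and a power of two $\alpha\le a/(30\kappa d)$.

\subsection{A speed limit}

Given an integer $r\ge1$, let $\zeta^A$ be the first time at which some path from $A$ has made more than $\kappa r$ jumps in a time interval of length at most $r$. For a path $\gamma$ from $A$ and $s\le t<\zeta^A$,
\begin{equation}\label{E:limit}
|\gamma_t-\gamma_s|\le\kappa r\lceil(t-s)/r\rceil\le\kappa(t-s+r),
\end{equation}
and any height varies along $\gamma$ by at most twice these bounds. By \eqref{E:jumps}, we have $\P(\cN_{2r}\ge\kappa r)\le e^{-r}$. A union bound over the times in $r\N$ and the sites within distance $\kappa(t+r)$ of $A$ gives
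\begin{equation}\label{E:zeta}
\P(\zeta^A\le t)\le C|A|(t+r)^{d+1}e^{-r}.
\end{equation}
If we restart the process at a stopping time $\tau$ from a subset of $\xi^A_\tau$, and $\zeta'$ is the corresponding time for the restarted process, then $\zeta^A\le\tau+\zeta'$. We use this without further mention.

\subsection{Fast paths and good scales}

Let $\theta\in(0,v)$, $w\in W$ and $\hat w=w/v$. An open path is \emph{fast} if $\gamma_t\cdot\hat w\ge(v-\theta)t$ at each time $t\in\{1,2,4,\dots\}$ of its life, its initial time excepted. Let $E_j$ be the event that a fast path goes from $(0,0)$ to time $2^j$. The sequence $\pi_j=\P(E_j)$ is non-increasing, does not depend on $w$, and tends to $0$ by Proposition~\ref{P:known}.

\begin{lemma}\label{L:poly}
For each $\theta$, we have $\pi_j\ge2^{-(3d+3)j}$ for all large $j$.
\end{lemma}

\begin{proof}
We first check that for all $s>0$ and $n\ge1$,
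\begin{equation}\label{E:hammersley}
\E\sum_{x\in\xi_n}e^{s(x\cdot\hat w-vn)}\ge1 .
\end{equation}
Otherwise, by continuity, the left-hand side remains smaller than some $\rho<1$ when $\lambda_c$ is replaced by some $\lambda>\lambda_c$, and $v$ by some $v'\in(0,v)$. By additivity and the Markov property, the sum of $e^{s(x\cdot\hat w-v'kn)}$ over the sites infected during $[kn,(k+1)n]$ then has $\P_\lambda$-expectation $O(\rho^k)$. So almost surely, for large $k$, all these sites satisfy $x\cdot\hat w<v'kn$. This contradicts \eqref{E:shape}, because $w\in\shape{\lambda}$.

Take $s=2(d+1)\log n/(\theta n)$ in \eqref{E:hammersley}. The sites with $x\cdot\hat w<(v-\theta/2)n$ contribute at most $n^{-d-1}\E|\xi_n|=o(1)$. By \eqref{E:jumps}, the second moment of the sum is polynomially bounded in $n$. Hence the event $\{\xi_n\not\subset\Ball((v+\theta/2)n)\}$ contributes $o(1)$, by \eqref{E:LD} and the Cauchy--Schwarz inequality. There remain at most $Cn^d$ terms, each at most $n^{d+1}$. For large $n$, we conclude that with probability at least $cn^{-2d-1}$, some path $\gamma$ from the origin has $\gamma_n\cdot\hat w\ge(v-\theta/2)n$.

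Let $n=\lceil8\kappa/\theta\rceil2^j$. By \eqref{E:zeta} with $r=2^j$, we may also require $\zeta^{\{0\}}>n$. Let $t$ minimize $\gamma_t\cdot\hat w-(v-\theta)t$ among the integers of $[0,n]$. Then $|\gamma_n-\gamma_t|\ge\theta n/2$, so $n-t\ge2^j$ by \eqref{E:limit}. The translate of $E_j$ by $(\gamma_t,t)$ therefore occurs. There are at most $Cn^{d+1}$ possible values for $(\gamma_t,t)$, whence $\pi_j\ge cn^{-3d-2}$.
\end{proof}

Set $D=3d+4$. As $2^{Dj}\pi_j\to\infty$, infinitely many integers $J$ satisfy
\begin{equation}\label{E:record}
\forall j\le J\qquad2^{Dj}\pi_j\le2^{DJ}\pi_J .
\end{equation}
Our parameters are chosen in the following order, and all later statements are understood with these choices.
\begin{itemize}
\item $\eta\in(0,1/(64d)]$ is a small error probability, fixed in Section~6.
\item $\eps$ is a power of two, small enough in terms of $\eta$, $d$ and $W$.
\item $\theta\in(0,v)$ satisfies $4v\theta+\theta^2\le\eps^2$.
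\item $J$ satisfies \eqref{E:record} and is large enough in terms of all the above.
\item $r$ is the power of two in $[J^2,2J^2)$.
\end{itemize}
A \emph{good scale} is a number $m=2^j$ with $J/2\le j<J$ and $\pi_{j+1}\ge4^{-D}\pi_j$. By \eqref{E:record}, $\pi_{J-k}/\pi_J\le2^{Dk}$. Hence, for $1\le k\le J/2$,
\begin{equation}\label{E:density}
\text{at most $k/2$ of the scales $2^{J-k},\dots,2^{J-1}$ are not good.}
\end{equation}
In particular $2^{J-1}$ is a good scale.

\section{Construction of a trial}

A trial is an attempt to grow a straight path from one site. It comes with a clock $\ell$, which measures the time and the room that the trial has used. The point of the next statement is that the clock is rarely large, compared with the probability of success.

\begin{prop}\label{P:trial}
Let $m$ be a good scale and $w\in W$. There is an adapted, non-decreasing, right-continuous process $(\ell_s)_{0\le s\le m}$, with $\ell_0\ge1$, which has the following property. Let $F$ be the event that $\ell_s\ge s$ for all $s\le m$, and that some path $\gamma$ from the origin satisfies
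\begin{equation}\label{E:tube}
\forall s\le m\qquad|\gamma_s-sw|\le\eps\min(\ell_s,4m)+4\kappa r .
\end{equation}
Then, with $q=\P(F)$,
\begin{equation}\label{E:clock}
\forall u>0\qquad\P(\ell_m\ge u)\le Cqm/u .
\end{equation}
\end{prop}

The case $u=1$ gives $q\ge c/m$. The trial will imitate the future of a pivotal point of a fast path. Throughout this section, $m=2^j$ and $w$ are fixed.

\subsection{Pivotal points}

For $t\le2m$, let $\Gamma_t$ be the set of sites $x$ such that a fast path goes from $(x,t)$ to time $2m$. It is independent of $\cF_t$. For $x\in A$, set
$$f_t(A)=\P(A\cap\Gamma_t\ne\varnothing),\qquad\delta_t(x,A)=f_t(A)-f_t(A\setminus\{x\})=\P(A\cap\Gamma_t=\{x\}).$$
Given $t_0\le2m$ and a finite set $A$, let $\chi_t$ be the set of sites reached at time $t\in[t_0,2m]$ by the fast paths starting in $A\times\{t_0\}$. Then $f_t(\chi_t)=\P(\chi_{2m}\ne\varnothing\,|\,\cF_t)$ is a bounded martingale. Like every martingale in a Poisson filtration, it is purely discontinuous and jumps only at marks.

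A \emph{point} is a pair $z=(y,t)$ with $y\in\chi_t$, and we set $\delta(z)=\delta_t(y,\chi_t)$. We say that $z$ is \emph{pivotal} if $\chi_t\cap\Gamma_t=\{y\}$. Given $\cF_t$, this has probability $\delta(z)$. We say that $z$ is a \emph{birth} if $y\notin\chi_{t-}$. On the points with $t>t_0$, let $\varpi$ be the sum of the Lebesgue measure on the time lines and of a unit mass at each birth. In the expectation of an integral against $\varpi$, we may replace an event that depends on the marks after $z$ by its conditional probability. This follows from Fubini's theorem and from the strong Markov property at the births.

A point $z$ \emph{dominates} a point $z'$ if every fast path from $A\times\{t_0\}$ to $z'$ goes through $z$. This relation does not change if $\chi$ is restarted from its value at the time of $z$, or at an earlier time. A pivotal point dominates all later pivotal points. Set
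$$c_0=4^{-D-1},\qquad\beta=\frac{c_0}{20+4\kappa},\qquad\bar\delta(z)=\delta(z)\1_{\{\delta(z)\ge\beta/m\}}.$$
A \emph{state} is a triple $(t_0,A,x)$ with $x\in A$ and $\delta_{t_0}(x,A)\ge\beta/m$. For such a state and $t\in[t_0,2m]$, let
$$L_t=\sup_{z'}\int\1_{\{z\text{ dominates }z'\}}\,\bar\delta(z)\,\varpi(dz),$$
where $z'$ runs over the points of time at most $t$ that are dominated by $(x,t_0)$. The process $L$ is adapted, non-decreasing and right-continuous. For a point $z=(y,t)$ with $\bar\delta(z)>0$, we write $L^z$ for the process attached to the state $(t,\chi_t,y)$.

\begin{lemma}\label{L:lineage}
For every state and every $u>0$, $\ \P(L_{2m}>u)\le64\,\delta_{t_0}(x,A)/u$.
\end{lemma}

\begin{proof}
Let $\chi'$ be defined like $\chi$, with $A\setminus\{x\}$ in place of $A$. The points dominated by $(x,t_0)$ form the set $\mathcal D=\{(y,t):\ y\in\chi_t\setminus\chi'_t\}$. The process $Y_t=f_t(\chi_t)-f_t(\chi'_t)$ is a non-negative martingale which starts from $\delta_0=\delta_{t_0}(x,A)$. For $z=(y,t)\in\mathcal D$, we have $\delta(z)\le Y_t$. A cross at such a point makes $Y$ jump by $-\delta(z)$, and a birth at such a point makes it jump by $\delta(z)$.

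Let $b>0$. Apply It\^o's formula to the concave function $\psi(y)=b^2-((b-y)^+)^2$. Every term $\psi(Y_t)-\psi(Y_{t-})-\psi'(Y_{t-})\Delta Y_t$ is non-positive, and it equals $-(\Delta Y_t)^2$ when both $Y_{t-}$ and $Y_t$ are at most $b$. As $0\le\psi(y)\le2by$ for $y\ge0$, we obtain the following form of a lemma of Burkholder~\cite{Bur}:
\begin{equation}\label{E:burk}
\E\int_{\mathcal D}\delta(z)^2\1_{\{Y_t\le b\}}\,\varpi(dz)\le\E\sum_t(\Delta Y_t)^2\1_{\{Y_{t-}\le b,\,Y_t\le b\}}\le2b\delta_0 .
\end{equation}

Take $b=u/32$, and suppose that $L_{2m}>u$ and $\sup Y\le b$. There is a point $z'\in\mathcal D$ whose dominators carry a mass larger than $u$ for $\bar\delta\varpi$. These dominators belong to $\mathcal D$, there is at most one of them at each time, and their atoms are at most $b$. Consider those which are strictly followed by a mass larger than $u/4$. They carry a mass at least $u-u/4-b\ge u/2$, and each of them satisfies $L^z_{2m}>u/4$. Thus
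$$\int_{\mathcal D}\bar\delta(z)\1_{\{Y_t\le b\}}\1_{\{L^z_{2m}>u/4\}}\,\varpi(dz)\ge u/2 .$$
Let $U(u)$ be the supremum of $u\P(L_{2m}>u)/\delta_0$ over all states. The inequalities of Doob and Markov, together with \eqref{E:burk}, give
$$\P(L_{2m}>u)\le\frac{\delta_0}b+\frac2u\cdot\frac{4U(u/4)}u\cdot2b\delta_0 .$$
This means that $U(u)\le32+U(u/4)/2$. Since $U(u)\le um/\beta$, iteration yields $U(u)\le64$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:trial}}

To a state $(t_0,A,x)$ with $t_0\le m$, attach the clock
$$\ell_s=\frac m\beta\big(\delta_{t_0}(x,A)+L_{t_0+s}\big),\qquad0\le s\le m,$$
and the event $F$ of the statement, with $(x,t_0)$ as the origin of space-time. Then $\ell_0\ge1$, and Lemma~\ref{L:lineage} gives $\P(\ell_m\ge u)\le C\delta_{t_0}(x,A)m/u$. By translation invariance of the marks, it is enough to find one such state with
\begin{equation}\label{E:goal}
\P(F)\ge c_0\,\delta_{t_0}(x,A).
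\end{equation}

We look for it along the process $\chi$ started from $\{0\}$ at time $0$. The martingale $Z_t=f_t(\chi_t)$ has mean $\pi_{j+1}$ and takes values in $[0,1]$, and $Z_m$ vanishes outside $E_j$. Since $m$ is a good scale,
$$4^{-D}\pi_{j+1}\le\pi_{j+1}^2/\pi_j\le\E Z_m^2\le\pi_{j+1}.$$
Now $\E Z_m^2-\pi_{j+1}^2$ is the expected sum of the squared jumps of $Z$ up to time $m$, and $\pi_{j+1}$ is small when $J$ is large. Hence
\begin{equation}\label{E:variance}
2c_0\pi_{j+1}\le\E\int_{t\le m}\delta(z)^2\,\varpi(dz)=\E\int_{t\le m}\delta(z)\1_{\{z\text{ pivotal}\}}\,\varpi(dz)\le\pi_{j+1}.
\end{equation}
Pivotal points exist only on $E_{j+1}$, and they lie on every path that realizes this event. We discard three parts of the last integral.

First, let $\Omega_0$ be the event that $\zeta^{\{0\}}>2m$, and that no open path starting in $\Ball(4\kappa m)$ at a time of $r\N\cap[0,2m)$ moves by more than $(v+\theta)r$ in time $r$. By \eqref{E:LD} and \eqref{E:zeta}, $\P(\Omega_0^c)$ decays exponentially in $J^2$, while $\pi_{j+1}\ge2^{-DJ}$. The integral is at most $2m+\cN_{2m}$. By the Cauchy--Schwarz inequality, the contribution of $\Omega_0^c$ is at most $c_0\pi_{j+1}/2$.

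Second, on $E_{j+1}\cap\Omega_0$, choose a fast path $\gamma$ from $(0,0)$ to time $2m$. It makes at most $2\kappa m$ jumps, so the pivotal points with $\delta(z)<\beta/m$ contribute at most $(2+2\kappa)\beta$.

Third, we remove the pivotal points which are followed by too few others. The velocities $y_k=(\gamma_{(k+1)r}-\gamma_{kr})/r$, for $0\le k<2m/r$, satisfy $|y_k|\le v+\theta$, and the average of $y_k\cdot\hat w$ is at least $v-\theta$. The average of $|y_k-w|^2$ is therefore at most
$$(v+\theta)^2-2v(v-\theta)+v^2=4v\theta+\theta^2\le\eps^2 .$$
Let $\nu$ be the measure on $[0,2m]$ with density $1+|y_k-w|/\eps$ on $[kr,(k+1)r)$. Its total mass is at most $4m$, and
\begin{equation}\label{E:nu}
s\le\nu[t,t+s],\qquad|\gamma_{t+s}-\gamma_t-sw|\le\eps\,\nu[t,t+s]+4\kappa r .
\end{equation}
Let $\sigma$ be the projection on the time axis of the measure $\bar\delta\,\1_{\{\text{pivotal}\}}\varpi$. Call $t\le m$ \emph{regular} if $\sigma[t,t+s]\ge\frac\beta m\nu[t,t+s]$ for all $s\le m$. Each time which is not regular lies in an open interval $I$ with $\sigma(I)<\frac\beta m\nu(I)$. A compact subset of the union of these intervals can be covered by finitely many of them, with overlap at most two. So the times which are not regular have $\sigma$-measure at most $2\cdot\frac\beta m\cdot4m=8\beta$.

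The last two parts add up to at most $c_0/2$ on $E_{j+1}\cap\Omega_0$. Let $z=(\gamma_t,t)$ be a pivotal point with $\bar\delta(z)>0$ and $t$ regular. As pivotal points dominate the later ones, $\delta(z)+L^z_{t+s}\ge\sigma[t,t+s]$. The clock of the state $(t,\chi_t,\gamma_t)$ thus satisfies $\ell_s\ge\nu[t,t+s]$. By \eqref{E:nu}, the event $F$ attached to this state, which we denote by $F^z$, occurs. With \eqref{E:variance}, we get
$$\E\int_{t\le m}\bar\delta(z)\1_{F^z}\,\varpi(dz)\ge c_0\pi_{j+1}\ge c_0\,\E\int_{t\le m}\bar\delta(z)\delta(z)\,\varpi(dz).$$
Replacing $\1_{F^z}$ by its conditional expectation, we see that some state satisfies \eqref{E:goal}. \qed

\medskip
The set $A$ of the selected state serves only to compute the clock. The path in \eqref{E:tube} starts from a single site, and no other site has to be infected.

\section{Launching many trials}

We now give a condition under which one of the trials started from a random set succeeds. Let $w\in W$ and $\rho_i=\max(\eps2^i,r)$. A \emph{$w$-box of order $i\ge0$} is a set
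$$\{(x,t):\ s\le t<s+2^i,\ x-tw\in y+[0,\rho_i)^d\},\qquad s\in\Z,\ y\in\Rd .$$
For a sequence $h=(h_i)_{i\ge0}$ of positive integers, let $\|h\|=\sum_i2^{-i}h_i$. A subset of $\Zd\times\N$ is \emph{$(w,h)$-sparse} if it has at most $h_i$ points in each $w$-box of order $i$, for every $i$. A set is \emph{$(w,h,M)$-rich} if it contains a $(w,h)$-sparse set with $M$ points.

Given a good scale $m$, a \emph{$w$-branch} from $(x,t)$ is an open path $\gamma$ with $\gamma_t=x$ and $|\gamma_{t+s}-x-sw|\le5\eps m$ for all $s\in[0,m]$. For large $J$, a path satisfying \eqref{E:tube} is a $w$-branch.

\begin{prop}\label{P:launch}
Let $m$ be a good scale. Let $\cZ\subset\Zd\times\N$ be a random set whose section at each time $t$ is finite and $\cF_t$-measurable. Let $\mathsf{Rich}$ be the event that $\cZ$ is $(w,h,M)$-rich, and $\mathsf{Br}$ the event that a $w$-branch starts from a point of $\cZ$. Then, with $V=m\|h\|/M$,
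$$\P(\mathsf{Rich}\setminus\mathsf{Br})\le CV\qquad\text{and}\qquad\P(\mathsf{Br})\ge\frac{c\,\P(\mathsf{Rich})}{1+V}.$$
\end{prop}

\begin{proof}
\emph{Selection of the starting points.} Call a box of order $i$ standard if $s\in2^i\Z$ and $y\in\rho_i\Zd$. Two standard boxes are nested or disjoint. Examine the points of $\cZ$ by increasing time, breaking ties lexicographically. Select a point if fewer than $M$ points have been selected so far and if, for each $i$, its standard box of order $i$ contains fewer than $h_i$ selected points. Let $I_z$ be the indicator that $z=(x,t)$ is selected, which is $\cF_t$-measurable, and let $I=\sum_zI_z\le M$.

We claim that $I=M$ on $\mathsf{Rich}$. Let $P\subset\cZ$ be sparse with $M$ points, and suppose that $I<M$. Call a standard box of order $i$ full if it contains $h_i$ selected points. We have $h_i\ge M$ for large $i$, since $P$ fits in one box. Each full box is thus contained in a maximal one. A maximal full box contains at least as many selected points as points of $P$, and all points of $P$ outside the full boxes are selected. So $I\ge M$, a contradiction.

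\emph{Coupling of the trials.} Give each $z=(x,t)\in\Zd\times\N$ a private independent copy of the graphical construction. Let $(\cG_s)$ be the filtration of all marks, true and private. We run the trial of Proposition~\ref{P:trial} from $z$, with clock $\ell^z$, on the following marks. At time $t+s$, it uses the true marks of the sites $y$ such that
\begin{equation}\label{E:region}
|y-x-sw|\le\eps\min(\ell^z_{s-},4m)+4\kappa r,
\end{equation}
and its private marks at all other sites. The clock is frozen at age $m$. This definition is not circular: the clock is computed from the marks of the finite set $\chi$, so we can proceed from one such mark to the next.

The region \eqref{E:region} is predictable. Hence the marks used by the trial are $(\cG_s)$-Poisson processes with the right rates. In particular, its success event $F_z$ has probability $q$, and $(F_z,\ell^z)$ is independent of $\cG_t$. On $F_z$, the path given by \eqref{E:tube} sees only true marks, so a $w$-branch starts from $z$.

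\emph{Correlations.} Let $z=(x,t)$ and $z'=(x',t')$ with $t\le t'$. Let $i=i(z,z')$ be the smallest $i\ge0$ such that
$$t'-t\le2^i\qquad\text{and}\qquad|x'-x-(t'-t)w|\le2\eps2^i+8\kappa r .$$
Set $u=2^i/8$, $R_z=\{\ell^z_m\ge u\}$ and $X^z_i=q\1_{R_z}+\P(R_z)\1_{F_z}$. By \eqref{E:clock},
\begin{equation}\label{E:Xi}
\E X^z_i\le Cq^2m2^{-i}.
\end{equation}
We claim that
\begin{equation}\label{E:cov}
\E\big[(\1_{F_z}-q)(\1_{F_{z'}}-q)\,\big|\,\cG_{t'}\big]\le\E[X^z_i\,|\,\cG_{t'}].
\end{equation}
The left-hand side is $\P(F_z\cap F_{z'}|\cG_{t'})-q\P(F_z|\cG_{t'})$. If $u\le1$, then $\P(R_z)=1$ and \eqref{E:cov} is clear. Otherwise, by minimality of $i$, one of two cases occurs.

In the first case, $t'-t>4u$. If $u\ge m$, then $F_z\in\cG_{t'}$ and the left-hand side is zero. If $u<m$, then $F_z\subset\{\ell^z_u\ge u\}\subset R_z$, and the event in the middle belongs to $\cG_{t'}$. So $\P(F_z\cap F_{z'}|\cG_{t'})\le q\P(R_z|\cG_{t'})$.

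In the second case, $|x'-x-(t'-t)w|>2(4\eps u+4\kappa r)$. For an event determined by one trial, the conditional probability given $\cG_s$ is a bounded, purely discontinuous martingale, which jumps only at marks used by that trial. The product of two such martingales, one for $z$ and one for $z'$, is therefore a martingale as long as the two regions \eqref{E:region} are disjoint. If $u\ge m$, they are always disjoint, and the left-hand side of \eqref{E:cov} is zero. If $u<m$, let $\tau$ be the first time in $[t',t'+m]$ at which one of the two clocks is at least $u$, with $\tau=t'+m$ if there is none. The regions are disjoint during $(t',\tau]$. On $F_z\cap F_{z'}$, one of $R_z$, $R_{z'}$ has occurred by time $\tau$. Hence
\begin{align*}
\P(F_z\cap F_{z'}|\cG_{t'})&\le\E\big[\P(R_z|\cG_\tau)\P(F_{z'}|\cG_\tau)+\P(F_z|\cG_\tau)\P(R_{z'}|\cG_\tau)\,\big|\,\cG_{t'}\big]\\
&=q\,\P(R_z|\cG_{t'})+\P(R_z)\,\P(F_z|\cG_{t'}),
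\end{align*}
and \eqref{E:cov} is proved.

\emph{Second moment.} Let $X=\sum_zI_z\1_{F_z}$, so that $\E X=q\,\E I$ and $\{X>0\}\subset\mathsf{Br}$. For fixed $z$ and $i$, the points $z'$ with $i(z,z')=i$ are covered by $C$ standard boxes of order $i$. At most $Ch_i$ of them are selected. Since $I_zI_{z'}$ is $\cG_{t'}$-measurable, \eqref{E:cov} and \eqref{E:Xi} give
\begin{align*}
\E(X-qI)^2&\le2\sum_{z,z':\,t\le t'}\E\big[I_zI_{z'}X^z_{i(z,z')}\big]\\
&\le C\sum_z\sum_ih_i\,\E[I_zX^z_i]\le Cq^2m\|h\|\,\E I .
\end{align*}
Chebyshev's inequality gives $\P(I=M,X=0)\le CV$. Moreover, we have $\E X^2\le Cq^2M(1+V)\E I$, so
$$\P(X>0)\ge\frac{(\E X)^2}{\E X^2}\ge\frac{c\,\E I}{M(1+V)}\ge\frac{c\,\P(\mathsf{Rich})}{1+V}.\qedhere$$
\end{proof}

\section{Induction on scales}

In this section we show that a cluster which moves transversally to $w$ is rich, with a small value of $V$.

Let $\phi$ be a height and $n>0$, and let $\cB\subset\R$ be $2n$-separated, meaning that its points are at mutual distance at least $2n$. An open path \emph{crosses $(\phi,\cB,n)$} if, for some $b\in\cB$, its height is at most $b$ at one integer time and at least $b+n$ at another, in either order.

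We say that $\cP(n,\Lambda,\eta)$ holds if there exist $h$ and $M$, with $n\|h\|/M\le\Lambda$, that have the following property. Take any $w\in W$, any $w$-height $\phi$, any $2n$-separated set $\cB$ and any finite set $A$. Let $T$ be the first time by which a path from $A$ has crossed $(\phi,\cB,n)$. Then
$$\P\left(\begin{array}{c}T<\zeta^A,\text{ and }\{(x,t)\in\cC^A:\ t\le T,\ \phi(x,t)\in\cB+[0,n]\}\\ \text{is not $(w,h,M)$-rich}\end{array}\right)\le\eta .$$
As $A$ and $\cB$ are arbitrary, this bound can be applied conditionally at any integer-valued stopping time. Our aim is the following.

\begin{prop}\label{P:cascade}
There is $n_*\in[2^{J-4/\sqrt\eps},2^{J-1/\sqrt\eps}]$ such that $\cP(n_*,C\sqrt\eps,\eta)$ holds.
\end{prop}

The $2d$ triples $(\phi,2n\Z,n)$ and $(\phi,n+2n\Z,n)$, where $\phi$ is a $w$-height, are called the \emph{$w$-gratings of width $n$}. By \eqref{E:geom1}, for integers $s<t$,
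\begin{equation}\label{E:grating}
|\gamma_t-\gamma_s-(t-s)w|\ge2n/a\ \Longrightarrow\ \gamma\text{ crosses a $w$-grating of width $n$ by time $t$.}
\end{equation}

\subsection{The contribution of a single path}

\begin{lemma}\label{L:base}
$\cP(16\kappa r,C\log r,0)$ holds.
\end{lemma}

\begin{proof}
Before $\zeta^A$, the height of a path varies by at most $2\kappa r$ in time $r$. A crossing path is thus within $2\kappa r$ of the level $b+8\kappa r$ at some integer time $t$ of its crossing, and it stays within $4\kappa r$ of this level until time $t+r$. Its positions at times $t,\dots,t+r-1$ form a sparse set, with $M=r$ and $h_i=\min(2^i,r)$.
\end{proof}

To pass from a width $n\ge r$ to a width $N\ge100dn$, we use the intermediate levels $\cB+o$, where $o$ belongs to
$$O=(N/3+4dn\,\N)\cap[N/3,2N/3].$$
The next lemma is deterministic.

\begin{lemma}\label{L:merge}
Let $n\|h\|/M\le\Lambda$ and let $k\ge1$ be an integer. There exist $h'$ and $M'$ with
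$$N\|h'\|/M'\le C_1\big(\Lambda/k+\eps\log(N/n)\big)$$
and the following property. Let $\phi$ be a $w$-height and let $\cB$ be $2N$-separated. Suppose that for at least half of the $o\in O$, we are given $k$ sets which are $(w,h)$-sparse, have $M$ points each, have their heights within $n$ of $\cB+o$, and are separated from each other by at least $n/\eps$ in time. Then the union of all these sets is $(w,h',M')$-rich.
\end{lemma}

\begin{proof}
The union has at least $M'=kM\lceil|O|/2\rceil\ge ckMN/n$ points. In a $w$-box of order $i$, the height varies by at most $\sqrt d\,\rho_i$. If $\rho_i\le n$, then $2^i\le n/\eps$, so the box meets at most one of the given sets, and we take $h'_i=h_i$. If $\rho_i>n$, then $\rho_i=\eps2^i$, and the box meets the sets of at most $C\min(\rho_i,N)/n$ values of $o$. We then take $h'_i=kM\lceil C\min(\rho_i,N)/n\rceil$. The union is $(w,h')$-sparse, and
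$$\|h'\|\le\|h\|+CkM\frac\eps n\log(N/n).\qedhere$$
\end{proof}

\begin{lemma}\label{L:extend}
If $n\ge r$ and $N\ge100dn$, then for every $\eta'\ge0$, $\cP(n,\Lambda,\eta')$ implies $\cP\big(N,C_1(\Lambda+\eps\log(N/n)),2\eta'\big)$.
\end{lemma}

\begin{proof}
A path that crosses $(\phi,\cB,N)$ crosses $(\phi,\cB+o,n)$ for every $o\in O$. For each $o$, the exceptional event in $\cP(n,\Lambda,\eta')$ has probability at most $\eta'$. By Markov's inequality, the probability that more than half of these events occur is at most $2\eta'$. We conclude by Lemma~\ref{L:merge} with $k=1$.
\end{proof}

\subsection{Returns to a level}

The lemmas above only give $\Lambda$ of order $\log r+\eps\log N$. To do better, we show that the cluster comes back several times to each intermediate level. We call \emph{passage at $\cB$} a crossing of $(\phi,\cB,n)$ or of $(\phi,\cB-n,n)$.

\begin{lemma}\label{L:steer}
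Assume $\cP(n,\Lambda,\eta)$, with $n\ge r$. Let $m$ be a good scale such that $\alpha^2m\ge n/\eps$. Let $\phi$ be a height, $\cB$ a $2n$-separated set, and $A$ a finite set whose sites have, at time $0$, heights within $8\kappa\alpha^2m$ of $\cB$. With probability at least
$$\frac c{1+\Lambda+\eps\log(m/n)},$$
either $\xi^A_{\alpha m}=\varnothing$, or $\zeta^A\le\alpha m$, or a path from $A$ makes a passage at $\cB$ by time $(1+\alpha)m$.
\end{lemma}

\begin{proof}
Write $\phi(x,t)=g\cdot(x-tw)$ and $A=A^-\cup A^+$, where the heights of $A^\pm$ lie in $\cB\pm[0,8\kappa\alpha^2m]$. Let $\Sigma^\pm$ be the event that $\xi^{A^\pm}_{\alpha m}\ne\varnothing$ and $\zeta^{A^\pm}>\alpha m$. If both have probability less than $1/4$, one of the first two alternatives holds with probability at least $1/2$. So assume that $\P(\Sigma^-)\ge1/4$, and take $w^+$ as in \eqref{E:geom2}. The case of $\Sigma^+$ is the same, with $w^-$.

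A path from $A^-$ makes a passage as soon as its height has increased by $a\alpha m/2$ at an integer time, because $8\kappa\alpha^2m+n\le a\alpha m/2$. On $\Sigma^-$, take a path $\gamma$ from $A^-$ of duration $\alpha m$. If $|\gamma_{\alpha m}-\gamma_0-\alpha mw^+|\le a\alpha m/2$, it makes a passage. Otherwise, by \eqref{E:grating}, it crosses a $w^+$-grating of width $n'=a^2\alpha m/4$. If the first case has probability at least $1/8$, we are done. If not, there is a fixed $w^+$-grating such that, with probability at least $1/(16d)$, $\Sigma^-$ occurs and this grating is crossed by time $\alpha m$.

Since $\eps$ is small, $n'\ge100dn$ and Lemma~\ref{L:extend} applies with $N=n'$. With probability at least $1/(16d)-2\eta\ge1/(32d)$, the set
$$\cZ=\{(x,t)\in\cC^{A^-}:\ t\le\alpha m,\ t<\zeta^{A^-}\}$$
is therefore $(w^+,h',M')$-rich, where $m\|h'\|/M'\le C(\Lambda+\eps\log(m/n))$. By Proposition~\ref{P:launch}, a $w^+$-branch starts from $\cZ$ with the announced probability. Follow a path from $A^-$ to its starting point, and then the branch. The height increases by at least
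$$-2\kappa(\alpha m+r)+(a-5\eps)m\ge a\alpha m/2,$$
so this path makes a passage.
\end{proof}

Fix an integer $K\ge\max(3,8C_1)$. Since $\eta\le1/128$, we have $(8\eta)^K\le\eta/4$.

\begin{lemma}\label{L:gain}
There exists $Q$, depending only on $\eta$, $d$ and $W$, such that the following holds. Assume $\cP(n,\Lambda,\eta)$ for a power of two $n\ge2^{J/2}$, and let $N\ge n$. Let $\cM$ be the set of good scales in $[n/(\eps\alpha^2),N/(100\kappa)]$. If
$$|\cM|\ge Q\big(1+\Lambda+\eps\log(N/n)\big),$$
then $\cP\big(N,C_1(\Lambda/K+\eps\log(N/n)),\eta\big)$ holds.
\end{lemma}

\begin{proof}
As $\cM$ is not empty, $N\ge100\kappa n/(\eps\alpha^2)$. Fix a $w$-height $\phi$, a $2N$-separated set $\cB$ and a finite set $A$. Let $T$ be the first crossing time of $(\phi,\cB,N)$, and let $h,M$ be given by $\cP(n,\Lambda,\eta)$.

Fix $o\in O$. Set $\tau_0=0$. For $i\ge1$, let $T_i$ be the first time by which an open path starting in $\xi^A_{\tau_{i-1}}\times\{\tau_{i-1}\}$ has made a passage at $\cB+o$, and let $\tau_i=T_i+n/\eps$. Call $i$ \emph{poor} if $T_i<\zeta^A$ and if the points of $\cC^A$ with time in $[\tau_{i-1},T_i]$ and height within $n$ of $\cB+o$ do not form a $(w,h,M)$-rich set. Given $\cF_{\tau_{i-1}}$, this has probability at most $2\eta$. Hence
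\begin{equation}\label{E:poor}
\P(\text{at least $K$ of the indices $1,\dots,2K$ are poor})\le4^K(2\eta)^K\le\eta/4 .
\end{equation}
We will prove that
\begin{equation}\label{E:returns}
\P(T<\zeta^A,\ T_{2K}>T)\le\eta/4 .
\end{equation}

Choose $\cM'\subset\cM$ with $|\cM'|\ge c|\cM|$, such that the ratios of successive elements are at least $4/\alpha^2$. For a given $i$ with $\tau_i<\infty$, the windows $[\tau_i+\alpha^2m,\tau_i+2m]$, $m\in\cM'$, are separated by at least $n/\eps$. At the beginning of each window, apply Lemma~\ref{L:steer} to the infected sites whose height is within $8\kappa\alpha^2m$ of $\cB+o$. Call the window \emph{conclusive} if one of the three alternatives of the lemma occurs. This is known at the end of the window. Given $\cF_{\tau_i}$, the number of conclusive windows thus dominates a binomial variable with mean at least $cQ$. We choose $Q$ so large that this number is less than $2K$ with probability at most $\eta/(8K)$.

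Suppose now that $T<\zeta^A$ and $T_{2K}>T$. Let $\gamma$ be a path from $A$ that completes a crossing of $[b,b+N]$ at time $T$, with $b\in\cB$. We assume that it goes upwards, the other case being symmetric. Let $t_1$ be the last integer time before $T$ at which its height is at most $b+o$. Let $t_2$ be the next integer time at which its height is at least $b+o+n$. By \eqref{E:limit}, the height is within $2n$ of $b+o$ at the integer times of $[t_1,t_2]$, and $T-t_2\ge N/(10\kappa)$.

Let $i$ be the largest index with $\tau_{i-1}\le t_1$. As $\gamma$ makes a passage during $[t_1,t_2]$, we have $T_i\le t_2$. So $i<2K$ and $t_1<\tau_i\le t_2+n/\eps$. It follows that all the windows attached to $\tau_i$ end before $T$. It also follows that at time $\tau_i+\alpha^2m$, the distance from the height of $\gamma$ to $b+o$ is at most
$$2n+2\kappa(n/\eps+\alpha^2m+r)\le8\kappa\alpha^2m .$$
The path $\gamma$ and the inequality $T<\zeta^A$ now exclude the first two alternatives of Lemma~\ref{L:steer}. Each conclusive window therefore contains a passage. Since $T_{2K}>T$, fewer than $2K$ windows are conclusive. A union bound over $i<2K$ proves \eqref{E:returns}.

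By \eqref{E:poor}, \eqref{E:returns} and Markov's inequality, the following holds outside an event of probability at most $\eta$. If $T<\zeta^A$, then for at least half of the $o\in O$, we have $T_{2K}\le T$ and at least $K$ of the indices $1,\dots,2K$ are not poor. Lemma~\ref{L:merge} with $k=K$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P:cascade}}

Set $n_k=2^{J-4^k}$. Let $k_1$ be the largest $k$ with $4^k\le J/2$, and $k_0$ the smallest $k$ with $4^k\ge1/\sqrt\eps$. We prove
\begin{equation}\label{E:induction}
\cP(n_k,C_2\eps4^k,\eta)
\end{equation}
for $k=k_1,k_1-1,\dots,k_0$. The proposition follows with $n_*=n_{k_0}$.

Lemmas~\ref{L:base} and~\ref{L:extend} give $\cP(n_{k_1},C(\log r+\eps J),0)$. We have $4^{k_1}>J/8$, and $\log r\le\eps J$ for large $J$. So \eqref{E:induction} holds for $k=k_1$ with a constant $C_2$, which we choose larger than $8C_1$.

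Assume \eqref{E:induction} for some $k>k_0$, and consider Lemma~\ref{L:gain} with $n=n_k$ and $N=n_{k-1}$. By \eqref{E:density}, there are at least $3\cdot4^{k-1}-4^k/2=4^{k-1}$ good scales in $[n,N)$. Since $4^k\ge1/\sqrt\eps$, we have for small $\eps$
$$|\cM|\ge4^{k-1}-C\log(1/\eps)\ge4^k/8\ge Q\big(1+(C_2+1)\eps4^k\big).$$
As $\log(N/n)\le4^k$, the lemma applies. The new value of $\Lambda$ is at most
$$C_1(C_2/K+1)\eps4^k\le C_2\eps4^{k-1}.$$
This is \eqref{E:induction} for $k-1$. \qed

\section{The block construction}

We now deduce from \eqref{E:hyp} that the critical process survives. In this section, $m$ is the good scale $2^{J-1}$. The first step is to show that a surviving infection spreads in all the directions of $W$.

\begin{lemma}\label{L:turn}
Let $A$ be contained in a cube of side $\alpha m$. With probability at least $1-C\eta$, either $\xi^A_{\alpha m}=\varnothing$, or for each $w\in W$ some path $\gamma$ from $A$ satisfies
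\begin{equation}\label{E:turn}
\forall t\le m\qquad|\gamma_t-\gamma_0-tw|\le6\kappa\alpha m .
\end{equation}
\end{lemma}

\begin{proof}
Let $n=av\alpha m/2$. Proposition~\ref{P:cascade} and Lemma~\ref{L:extend} give $\cP(n,C\sqrt\eps,2\eta)$. Take $w\in W$ and a $w$-grating of width $n$, with first crossing time $T$. Apply the first bound of Proposition~\ref{P:launch} to the points of $\cC^A$ of time at most $\min(T,2\alpha m)$. Here $V\le C\sqrt\eps\le\eta$. Using also \eqref{E:zeta}, we see that with probability at least $1-C\eta$, we have $\zeta^A>2m$ and the following holds for every $w\in W$: if a $w$-grating of width $n$ is crossed by a time $t\le2\alpha m$, then a $w$-branch starts from a point of $\cC^A$ of time at most $t$.

On this event, suppose that a path from $A$ lasts until time $\alpha m$, with displacement $y$. Fix $w\in W$. One of $|y-\alpha mw|$ and $|y+\alpha mw|$ is at least $v\alpha m=2n/a$. In the first case, \eqref{E:grating} yields a $w$-branch starting by time $\alpha m$. In the second case, it yields a $(-w)$-branch starting by time $\alpha m$. During its first $\alpha m$ units of time, this branch deviates from the velocity $w$ by at least $2v\alpha m-5\eps m\ge2n/a$. So it crosses a $w$-grating, and a $w$-branch starts by time $2\alpha m$.

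In both cases, follow a path from $A$ to the starting point of the $w$-branch, and then the branch. The left-hand side of \eqref{E:turn} is at most $2\kappa(2\alpha m+r)+5\eps m\le6\kappa\alpha m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Start the process from $A_0=\Ball(2\kappa m)\cap\Zd$. Partition $\Zd$ into cubes of side $\alpha m$, labelled by their centers $x$. A \emph{cell} is a pair $(x,k)$ with $k\in\N$, and $A_{x,k}$ is the set of infected sites of the cube $x$ at time $km/2$. The cell is \emph{active} if an open path of duration $\alpha m$ starts in $A_{x,k}\times\{km/2\}$ and stays within distance $2\kappa m$ of the cube. It is \emph{bad} if it is active and if, for some $w\in W$, no open path starting there satisfies the translate of \eqref{E:turn}. Given $\cF_{km/2}$, a cell is bad with probability at most $C\eta$. This event then depends only on the marks within distance $2\kappa m$ of the cube during $(km/2,km/2+m]$.

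\emph{The first cell.} On $\{\zeta^{\{0\}}>m\}$ we have $\xi_m\subset A_0$. The Markov property gives
$$\pi_J\le\pi_{J-1}\P(\xi^{A_0}_m\ne\varnothing)+\P(\zeta^{\{0\}}\le m).$$
The last term is at most $\pi_J/2$, by \eqref{E:zeta} and Lemma~\ref{L:poly}. By \eqref{E:record}, it follows that $\P(\xi^{A_0}_m\ne\varnothing)\ge2^{-D-1}$. Using \eqref{E:zeta} again, we obtain
\begin{equation}\label{E:start}
\P\big(\text{some cell $(x,0)$ with $|x|\le3\kappa m$ is active}\big)\ge2^{-D-2}.
\end{equation}

\emph{Steering.} If $(x,k)$ is active and not bad, then for each $w\in W$ there is an active cell $(x',k+1)$ with
$$|x'-x-wm/2|\le(6\kappa+d)\alpha m\le am/4 .$$
Given a target $y\in\Rd$, use \eqref{E:geom1} to choose $w$ with $w\cdot(x-y)\le-a|x-y|$. Then $|x'-x|\le\kappa m$ and
$$|x'-y|^2\le|x-y|^2-am|x-y|/2+\kappa^2m^2 .$$
Set $C_3=5\kappa^2/a$ and $C_4=\lceil9C_3^2\rceil$. If $|x-y|\ge4\kappa^2m/a$, the squared distance to $y$ decreases by at least $m^2$. Otherwise $|x'-y|\le C_3m$. Suppose that we start within $3C_3m$ of $y$ and meet no bad cell. Then we stay within $3C_3m$ of $y$, and after $C_4$ steps we are within $C_3m$ of $y$.

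\emph{Comparison with oriented percolation.} Let $y_i=(2iC_3m,0,\dots,0)$. For $(i,l)\in\Z\times\N$ with $i+l$ even, declare $(i,l)$ open if there is no bad cell $(x,k)$ with $|x-y_i|\le5C_3m$ and $lC_4\le k<(l+1)C_4$. Suppose that $(i,l)$ is open and that a cell within $C_3m$ of $y_i$ is active at step $lC_4$. Then there are active cells within $C_3m$ of $y_{i-1}$ and of $y_{i+1}$ at step $(l+1)C_4$.

Consider $p$ distinct sites $(i,l)$. If all are closed, each has a bad cell, and there are at most $C^p$ ways to choose these cells. From each choice we can extract $cp$ cells such that any two of them are either at least two steps apart in time, or at the same step and at distance larger than $6\kappa m$. By successive conditioning, the $p$ sites are all closed with probability at most $C^p(C\eta)^{cp}$. A bound of this form is all that the contour argument for oriented percolation uses (see \cite[Section 10]{Dur84}). The constants do not depend on $\eta$. We can thus fix $\eta$ so small that an infinite oriented path of open sites starts from $(0,0)$ with probability at least $1-2^{-D-3}$.

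Together with \eqref{E:start}, this shows that the critical process started from the finite set $A_0$ survives with probability at least $2^{-D-3}$. This contradicts Proposition~\ref{P:known}, so \eqref{E:hyp} is false. The compact sets $\shape{\lambda}$ therefore decrease to $\{0\}$ as $\lambda\downarrow\lambda_c$, and their radii tend to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The first statement follows from Theorem~\ref{T:main} and from the continuity on $(\lambda_c,+\infty)$ proved in \cite{GMT}.

For the second, choose $\lambda>\lambda_c$ such that $\shape{\lambda}\subset\Ball(\theta/2)$. By monotonicity and Proposition~\ref{P:known}, $\P_{\lambda_c}(H_t\not\subset\Ball(\theta t))$ decays exponentially. On the other hand, $\E_{\lambda_c}|\xi_t|\ge1$ for every $t$. Otherwise we would have $\E_\lambda|\xi_t|<1$ for some $\lambda>\lambda_c$, and the inequality $\E_\lambda|\xi_{kt}|\le(\E_\lambda|\xi_t|)^k$ would force extinction. With \eqref{E:jumps} and the Cauchy--Schwarz inequality, this gives $\P_{\lambda_c}(\xi_t\ne\varnothing)\ge c(1+t)^{-2d}$. The conditioning thus costs only a polynomial factor.
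\end{proof}

\end{document}
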